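# Every large tree with $n$ edges decomposes $K_{n,n}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Graham and Häggkvist conjectured that the edges of $K_{n,n}$ can be partitioned into copies of any given tree with $n$ edges. We prove this for all sufficiently large $n$, with no restriction on the tree.

## 1. Introduction

A graph $T$ *decomposes* $G$ if $E(G)$ can be partitioned into copies of $T$. The following bipartite counterpart of Ringel's conjecture appeared in 1989 [5].

**Conjecture (Graham–Häggkvist).** Every tree with $n$ edges decomposes $K_{n,n}$.

**Previous results.** The conjecture is known for special families of trees; see [5, 9]. Drmota and Lladó [2] showed that almost every $n$-edge tree decomposes $K_{2n,2n}$. For arbitrary trees, the best result I know of is an approximate one due to Matthes, as reported in [3]: $n$ copies of any $n$-edge tree pack into $K_{(1+o(1))n,(1+o(1))n}$.

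Ringel's conjecture has been proved for large $n$ [7, 13], but Müyesser and Pokrovskiy [14, Conjecture 6.1] record the bipartite problem as still open. The preprint [1] claims an algebraic proof of a statement implying both this conjecture and the graceful tree conjecture. The later papers [14] and [8], respectively, treat these as open, and nothing from [1] is used here.

**New results.**

**Theorem 1.** There is $n_0$ such that every tree with $n\ge n_0$ edges decomposes $K_{n,n}$.

Consequently such a tree decomposes $K_{an,bn}$ for all $a,b\ge1$. Together with [13], this shows that it also decomposes every $K_{2an+1}$, which is an edge-disjoint union of copies of $K_{2n+1}$ and $K_{2n,2n}$. We do not treat small $n$, or the wider conjecture of Graham and Häggkvist about arbitrary regular hosts.

Let $F$ be a forest with bipartition $(A,B)$. A *rainbow labelling mod $n$* is a map $\varphi:V(F)\to\mathbb Z_n$, injective on $A$ and on $B$, for which the *colours* $\varphi(a)+\varphi(b)$, $ab\in E(F)$, are distinct.

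**Theorem 2.** For every $\delta>0$ and all sufficiently large $n$, every tree with $n$ edges and at least $\delta n$ non-leaf vertices has a rainbow labelling mod $n$.

**Method.** The starting point is the key idea of Montgomery, Pokrovskiy and Sudakov [12]. Large stars are embedded deterministically, and the random choices of vertices and colours are coupled along these stars, so that what remains is still random. We implement this with short intervals of $\mathbb Z_n$. A related splitting of trees appears in [8].

To use the last colours exactly, we use augmenting paths or Montgomery's distributive absorption [11]. The division into a leaf case and a path case, the use of colour-switching paths, and the role of Proposition 7(b) follow [13].

Trees consisting almost entirely of leaves present a further difficulty: a single copy can fill almost a whole side of $K_{n,n}$. We handle these by applying Theorem 2 at a smaller scale and gluing the resulting decompositions with Galvin's theorem.

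**Tools.** We use four published results.

* **Galvin [4].** If every edge of a bipartite multigraph of maximum degree $\Delta$ has a list of $\Delta$ colours, then there is a proper edge-colouring from the lists.
* **Kahn [6, Theorem 1.2].** For all $K$ and $\xi>0$ there is $\zeta>0$ with the following property. Suppose a hypergraph with edges of size at most $K$ has a fractional matching of total weight $w$, in which the edges containing any two given vertices have total weight less than $\zeta$. Then it has a matching of size at least $(1-\xi)w$.
* **Templates ([11]; see [13, §2.2] for this form).** For large $h$ and $0\le r\le h$, there is a bipartite graph of maximum degree at most $100$ with $3h$ left vertices, $2h$ *fixed* right vertices and $h+r$ *flexible* right vertices, which has a perfect matching after any $r$ flexible vertices are deleted.
* **McDiarmid [10].** If $f$ is a function of independent variables and the $i$th variable affects it by at most $c_i$, then $\mathbb P(|f-\mathbb Ef|\ge u)\le2\exp(-2u^2/\sum c_i^2)$.

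## 2. Theorem 2 implies Theorem 1

Suppose an $m$-edge tree has a rainbow labelling $\varphi$ mod $m$. The $m$ embeddings
$$a\mapsto\varphi(a)+x,\qquad b\mapsto\varphi(b)-x\qquad(x\in\mathbb Z_m)$$
decompose $K_{m,m}$. In this *cyclic decomposition*, each vertex of the tree is mapped exactly once to each vertex on its side.

**Lemma 3 (gluing).** Let $T$ be an $n$-edge tree with bipartition $(A,B)$. Let $n=\sum_i n_i$ with $1\le n_i\le n/4$, and let $0\le\alpha\le n/2$. Suppose that, for each $i$, deleting some $\alpha$ leaves of $T$ in $A$ and some $n-n_i-\alpha$ leaves of $T$ in $B$ gives a tree $T_i$ with a rainbow labelling mod $n_i$. Then $T$ decomposes $K_{n,n}$.

*Proof.* Identify both sides $X,Y$ of $K_{n,n}$ with $\mathbb Z_n$. Partition $\mathbb Z_n$ into intervals of lengths $n_i$, with copies $X_i\subseteq X$ and $Y_i\subseteq Y$. Decompose $X_i\times Y_i$ cyclically into $n_i$ copies of $T_i$, mapping $A$ into $X_i$.

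Put $w=\lfloor n/4\rfloor$. Call $xy\in X\times Y$ *red* if $y-x\in\{w,\dots,w+\alpha-1\}$. The red graph is $\alpha$-regular. It avoids every $X_i\times Y_i$, since $n_i\le w$ and $2w+\alpha\le n$. Call the other unused edges *blue*. Each vertex of $X_i$ has blue degree $n-n_i-\alpha$.

Fix $i$ and form a bipartite multigraph between $Y_i$ and the set of copies of $T_i$. For each copy and each missing leaf in $A$, join the copy to the image of that leaf's neighbour. This multigraph is $\alpha$-regular, because the decomposition is cyclic.

Give each edge at $y\in Y_i$ the list of the $\alpha$ red neighbours of $y$. Apply Galvin's theorem, and map each missing leaf to the vertex chosen from its list. Properness at $y$ means that every red edge at $y$ is used exactly once. Properness at a copy means that its new leaves are distinct. They lie outside $X_i$, so they also avoid its old vertices.

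In the same way, attach the missing leaves in $B$ using the blue edges at $X_i$. Doing this for every $i$ completes all the copies and uses every edge exactly once. ∎

**Lemma 4 (one large star).** Let $T_0$ be a tree with bipartition $(A,B)$ and no leaf in $B$, and let $r\in A$. For all sufficiently large $m$, the $m$-edge tree obtained by adding leaves at $r$ has a rainbow labelling mod $m$.

*Proof.* This is clear if $B=\emptyset$. Otherwise root $T_0$ at $r$. Let $b_1$ be a neighbour of $r$, and let $b_2,\dots,b_j$ be the vertices of $B$ not adjacent to $r$. For each $i<j$ choose a child $a_i$ of $b_i$. Label $r$ by $0$, label $a_i$ by $x_{b_{i+1}}-x_{b_i}$, and label every other vertex $v$ by its own indeterminate $x_v$.

These labels are distinct linear forms. The colours are:

* $x_b$ on each edge $rb$;
* $x_{b_{i+1}}$ on $b_ia_i$;
* $x_b+x_{b_{i+1}}-x_{b_i}$ on $a_ib$, for each child $b$ of $a_i$;
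* $x_a+x_b$ on every other edge $ab$.

These forms are distinct too. (In the third type, the negative coefficient determines $i$.) Moreover, every label of $B$ occurs as a colour.

Substitute integers that keep distinct forms distinct, and reduce modulo any sufficiently large $m$. For each unused colour $c$, attach to $r$ a leaf labelled $c$. This label is new in $B$, since all old labels of $B$ are used colours. ∎

*Proof of Theorem 1.* Let $n_*\ge2$ be a threshold for Theorem 2 with $\delta=1/16$. Let $T$ have $n$ edges and $\nu$ non-leaves, with $n$ large. If $\nu\ge n/16$, use Theorem 2 and the cyclic decomposition.

Otherwise, name the sides so that $A$ contains no more leaves than $B$. Then $A$ contains at most $n/2$ leaves and $B$ contains at least $15n/32$. Note that for any $1\le m\le n/8$ we can write $n=\sum n_i$ with $m\le n_i<2m\le n/4$.

*Case 1: $\nu\ge n_*$.* Let $T_0$ consist of the non-leaves, together with one leaf at each vertex that has one. Then $e(T_0)<2\nu$, and $T_0$ still has $\nu$ non-leaves. Take $m=2\nu$. More than $n/4$ leaves of $B$ lie outside $T_0$, so we can restore some of them to obtain a tree $T_i$ with $n_i$ edges. Since $n_i\ge n_*$ and $\nu\ge n_i/4$, Theorem 2 labels $T_i$.

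*Case 2: $\nu<n_*$.* Some $r\in A$ is adjacent to at least $n/(4n_*)$ leaves. Let $T_0$ consist of the non-leaves, together with one leaf at each vertex of $B$ that has one. Then $T_0$ has no leaf in $B$, and there are boundedly many possibilities for $(T_0,r)$. Take $m$ to be a sufficiently large constant, and restore leaves at $r$ to obtain a tree $T_i$ with $n_i$ edges. Lemma 4 labels $T_i$.

In both cases Lemma 3 applies, with $\alpha$ the number of leaves of $A$ outside $T_0$. ∎

## 3. Packing systems of linear forms

It suffices to prove Theorem 2 along an arbitrary sequence of trees with $n\to\infty$. All asymptotic notation refers to such a sequence, and $n$ is always assumed large.

Let $X,Y,C$ be disjoint copies of $\mathbb Z_n$, called *layers*. They hold the labels of $A$, the labels of $B$, and the colours, respectively. Thus a labelling is rainbow exactly when it uses no element of $X\cup Y\cup C$ twice.

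We use a parameter $1\le\rho\le n^{1/10}$. A residue is *far* if its cyclic distance from $0$ exceeds $\rho$.

A *class* is a subset $W$ of one layer, with an assigned *density* $p(W)\le1$ bounded below by a positive constant. A *slot* consists of a class and an expression $\ell(z)+b$. Here $b\in\mathbb Z_n$, and the *linear part* $\ell$ is a nonzero integer linear form in $z=(z_1,\dots,z_d)$. A *system* $g$ is a nonempty list of slots. Its *complexity* is the maximum of $d$, the number of slots, and the absolute values of the coefficients of the linear parts.

* A vector $z\in\mathbb Z_n^d$ *fits* $g$ if the value of every slot lies in its class. It is a *placement* if, in addition, these values are distinct elements of $X\cup Y\cup C$.
* We write $\pi(g)$ for the product, over all slots, of the densities of their classes.
* The system is *separated* if $b-b'$ is far whenever two of its slots have expressions $\ell+b$ and $\ell+b'$ with the same linear part.

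A family of boundedly many disjoint classes is *typical* if, uniformly over separated systems $g$ of any fixed complexity,
$$\mathbb P(z\text{ fits }g)=\pi(g)+o(1)\qquad\text{for uniformly random }z.$$
In particular, $|W|=p(W)n+o(n)$ for each class.

A nonzero form with coefficients bounded by $K$ takes any given value with probability at most $K/n$. Hence deleting $o(n)$ elements preserves typicality. Also, the slots of a separated system of bounded complexity take distinct values with probability $1-O(1/n)$. A union bound gives the following.

**Lemma 5.** Over a typical family, a separated system $g$ of complexity at most a constant $K$ has a placement avoiding any given set of at most $\pi(g)n/(2K^2)$ elements. ∎

A *gadget* is a separated system in which every linear part has some coefficient equal to $\pm1$. Any two proportional linear parts of gadgets are therefore equal up to sign. The *offsets* of a gadget are the residues $b_j-\theta b_i$, over pairs of distinct slots with $\ell_j=\theta\ell_i$, $\theta=\pm1$. A collection of gadgets is *spread* if, uniformly in $x\in\mathbb Z_n$, only $o(n)$ of them have an offset within distance $\rho$ of $x$.

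**Lemma 6 (packing).** Let $\mathcal G$ be a spread collection of gadgets of bounded complexity over a typical family. Suppose each class $W$ occurs in at most $p(W)n$ slots in total. Then all but $o(n)$ of the gadgets have pairwise disjoint placements.

If each layer also has a *reserve* class in the family, occurring in no slot, then the remaining gadgets can be placed disjointly using the reserve classes instead of their own.

*Proof.* Note that $|\mathcal G|=O(n)$. If $g$ has $d$ variables and $z$ fits $g$, give $(g,z)$ weight $n^{-d}/\pi(g)$. The total weight for each $g$ is $1+o(1)$.

Fix a class $W$ of density $p$, occurring in $m$ slots. For $\omega\in W$, let $L(\omega)$ be the total weight of pairs $(g,z)$ in which a slot takes the value $\omega$, counted with multiplicity. Then $\sum_\omega L(\omega)=m+o(n)$. We claim that
$$\sum_{\omega\in W}L(\omega)^2=\frac{m^2}{pn}+o(n).\tag{1}$$

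Consider a slot $i$ of $g$ and a slot $i'$ of $g'$, both with class $W$. With $z,z'$ independent and uniform, this ordered pair contributes
$$\frac{\mathbb P\big(z\text{ fits }g,\ z'\text{ fits }g',\ \ell_i(z)+b_i=\ell'_{i'}(z')+b'_{i'}\big)}{\pi(g)\pi(g')}\tag{2}$$
to the left side of (1). The equation in (2) has probability $1/n$. Use it to eliminate a variable with coefficient $\pm1$, and drop the duplicate slot $i'$. This gives a system $g^*$ of bounded complexity with $\pi(g^*)=\pi(g)\pi(g')/p$.

The elimination annihilates exactly the multiples of $\ell_i(z)-\ell'_{i'}(z')$. So no linear part becomes zero, and two slots from the same gadget cannot violate separation. Slots $j$ of $g$ and $j'\ne i'$ of $g'$ acquire the same linear part only if $\ell_j=\theta\ell_i$ and $\ell'_{j'}=\theta\ell'_{i'}$ for some $\theta=\pm1$. Their difference is then
$$(b_j-\theta b_i)-(b'_{j'}-\theta b'_{i'}).$$
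If $j=i$, this is far because $g'$ is separated. Otherwise it is the difference of an offset of $g$ and an offset of $g'$.

Since $\mathcal G$ is spread, $g^*$ is therefore separated for all but $o(n^2)$ pairs of slots. For those pairs, (2) equals $(1+o(1))/(pn)$. Every other pair contributes $O(1/n)$. This proves (1).

Put $\mu=m/(pn)\le1$. The two moments give $\sum_{\omega\in W}(L(\omega)-\mu)^2=o(n)$. By Cauchy–Schwarz,
$$\sum_{\omega\in W}\max(L(\omega)-1,0)=o(n).$$

Form a hypergraph on $\mathcal G\cup X\cup Y\cup C$ with an edge for each placement, consisting of the gadget and its slot values. (Add the weights of coinciding edges.) Fitting vectors that are not placements have total weight $O(1)$. Reducing weights at overloaded vertices loses a further $o(n)$. We obtain a fractional matching of weight $|\mathcal G|-o(n)$.

It remains to bound pair weights. A gadget and an element have pair weight $O(1/n)$. Now fix two elements. Two slots with non-proportional linear parts take these values with probability $O(n^{-2})$, since their coefficient matrix has a bounded nonzero $2\times2$ minor. Such slots contribute $O(1/n)$ in total. Two slots with proportional linear parts can take these values only if the corresponding offset has a prescribed value. This occurs in $o(n)$ gadgets, each contributing $O(1/n)$.

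All pair weights are thus $o(1)$, and Kahn's theorem gives the first assertion. The second follows by applying Lemma 5 to the $o(n)$ remaining gadgets in turn. ∎

## 4. Labelling a forest and leaving typical sets unused

**Proposition 7.** Fix $\varepsilon>0$. Let $F$ be a forest with bipartition $(A,B)$, and let $Q\subseteq A$. Prescribe layers and densities $p_i\ge\varepsilon$ for some classes $W_i$. Suppose the sums of these densities in $X,Y,C$ are at most
$$1-\varepsilon-\frac{|A|}n,\qquad 1-\varepsilon-\frac{|B|}n,\qquad 1-\varepsilon-\frac{e(F)}n,$$
respectively. Then, for some $1\le\rho\le n^{1/10}$, there are a rainbow labelling $\varphi$ of $F$ mod $n$ and a typical family $(W_i)$ of unused elements, with the prescribed layers and densities, such that:

**(a)** $\varphi(v)$ is far whenever $\deg_F(v)\le\sqrt n$;

**(b)** for every $W_i\subseteq Y$ and $c\in\mathbb Z_n$, at least $p_i|Q|-\varepsilon n$ vertices $v\in Q$ satisfy $c-\varphi(v)\in W_i$.

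If $n$ is even, we may also prescribe the parity of the sum of $\varphi$ over one given vertex set containing a leaf of $F$.

*Proof.* Put $\eta=\varepsilon/10$.

**Step 1: split the forest.** Rank the vertices by decreasing degree. The sequence $t_0=\lceil\log n\rceil$, $t_{i+1}=t_i^4$ has unboundedly many terms below $n^{1/30}$. Since the degree sum is at most $2n$, one such term $t$ has the property that the vertices ranked $t+1,\dots,t^4$ have degree sum $o(n)$.

Set $\rho=t^3$. A *hub* is a vertex among the first $t$ with degree greater than $\sqrt n$. As $t\sqrt n=o(n)$,
$$\text{any }O(\rho)\text{ non-hubs have degree sum }o(n).\tag{3}$$

For any $K$, one can delete at most $|V(F)|/K$ vertices to leave components of order at most $K$: root the components, and repeatedly cut off a minimal rooted subtree of order at least $K$ by deleting its root. Taking $K$ to be a large constant, we obtain a set $S$ of size at most $\eta^2n/400$ that contains the hubs and leaves components of order at most $K$.

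While some path has both ends in $S$ and has one, two or three interior vertices, all outside $S$, add these vertices to $S$. Each addition reduces the number of components of $F[S]$. So at the end $|S|\le\eta^2n/100$.

Let $N$ be the set of vertices outside $S$ adjacent to a hub, and let $U=S\cup N$. Since no such short path remains:

* each vertex of $N$ has exactly one neighbour in $U$, which is a hub;
* each vertex outside $U$ has at most one neighbour in $U$, which is not a hub.

**Step 2: choose coupled random classes.** Put $V_1=Q$, $V_2=A\setminus Q$ and $V_3=B$, with layers $X,X,Y$, respectively. Partition $\mathbb Z_n$ into intervals of length $\rho$ or $\rho+1$, called *blocks*.

Independently give each block type $j\in\{1,2,3\}$ with probability $|N\cap V_j|/n+\eta$, and no type otherwise. A block of type $j$ *claims* both its copy in $C$ and its copy in the layer of $V_j$. Let $P_j$ be the class of labels claimed by blocks of type $j$, with density $|N\cap V_j|/n+\eta$.

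Distribute the unclaimed elements among the following disjoint classes:

* the prescribed classes $W_i$;
* $M_j$ in the layer of $V_j$, of density $|V_j\setminus U|/n+\eta$, for $j=1,2,3$;
* $M_0\subseteq C$, of density $(e(F)-e(F[U]))/n+\eta$;
* $R_\Lambda$ and $R'_\Lambda$, each of density $\eta$, in each layer $\Lambda$.

Specifically, if elements of a layer are claimed with probability $a$, then each unclaimed element independently joins a class of density $p$ in that layer with probability $p/(1-a)$. It may join no class. This is possible because, in each layer, $a$ and the listed densities sum to at most $1-\varepsilon+6\eta<1$.

Every element lies in a class of its layer with probability equal to that class's density, and distinct blocks are independent. For a system of complexity at most $\log n$, the choices in one block affect the proportion of fitting vectors by $O(\rho\log^2n/n)$. By McDiarmid's inequality, this proportion is within $n^{-1/10}$ of its mean, except with probability at most $\exp(-\sqrt n)$. There are only $\exp(O(\log^3n))$ such systems, so with high probability this holds for all of them.

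For a separated system $g$ of bounded complexity, the slot values lie in distinct blocks for all but an $O(\rho/n)$ proportion of vectors. The mean is therefore $\pi(g)+o(1)$. Thus, with high probability, all our classes together form a typical family. With high probability we also have:

**(R1)** For each $x\in\mathbb Z_n$, $e\in\{0,1\}$ and $\Lambda\in\{X,Y\}$, at least $\eta^2n/2$ values of $z$ satisfy $2z+e\in R_\Lambda$ and $2z+e+x\in R_C$.

**(R2)** Every interval of $t^2$ colours has at least $t^2/3$ elements outside $R_C$.

For (R1), the two events are independent if they concern different blocks. If they concern the same block, the second implies that the block has no type, and the first then has conditional probability at least $\eta$. So the mean proportion is at least $\eta^2$, and the concentration above applies.

For (R2), condition on the types. Colours then lie in $R_C$ independently, each with probability at most $1/2$, since $R'_C$ is equally likely. Apply McDiarmid's inequality and a union bound, using $t\ge\log n$.

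Fix an outcome with all these properties.

**Step 3: label $S$.** Order $S$ so that each vertex has at most one earlier neighbour. When labelling $v$, let $x$ be the label of that neighbour, or $0$ if there is none.

If $v$ is not a hub, choose a far unused label in the appropriate class $R_\Lambda$ such that $\varphi(v)+x$ is an unused element of $R_C$. This is possible by (R1), since at most $4|S|+O(\rho)$ values of $z$ are excluded.

If $v$ is a hub, choose $\varphi(v)\in\{1,\dots,t^2\}$, different from earlier hub labels, so that $\varphi(v)+x$ lies outside $R_C$ and was not used at an earlier hub step. This is possible by (R2), since $t^2/3>2t$.

This gives a rainbow labelling of $F[S]$. Let $Z$ consist of the labels that are not far and the at most $t$ colours used at hub steps. Delete $Z$ from all classes. Typicality is preserved.

**Step 4: label $N$.** Discard the $O(t)$ blocks with a copy meeting $Z$. For any hub $u$, each block $I$ contains at least $\rho-t^2$ elements $z$ with $z+\varphi(u)\in I$. So a block of type $j$ can accommodate $\rho-t^2$ neighbours of $u$ in $N\cap V_j$, using only labels and colours claimed by that block.

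Allocate different blocks to different hubs. We need at most $|N\cap V_j|/(\rho-t^2)+t$ blocks of type $j$. The number available is at least
$$\frac{|N\cap V_j|+\eta n-o(n)}{\rho+1}-O(t).$$
This suffices, since $t^2=o(\rho)$ and $t\rho=o(n)$. Now $F[U]$ is labelled, and its non-hubs have far labels.

**Step 5: label the rest.** For each component of $F-U$, form a system with a variable $z_v$ for each vertex and the following slots:

* $z_v$ in $M_j$, for each of its vertices $v\in V_j$;
* $z_v+z_w$ in $M_0$, for each of its edges $vw$;
* $z_v+\varphi(u)$ in $M_0$, for each edge $vu$ from the component to $U$.

By Step 1 these are gadgets of bounded complexity, and their offsets are the values $\pm\varphi(u)$ for the adjacent non-hubs $u\in U$. Only $O(\rho)$ vertices $u$ have $\pm\varphi(u)$ within distance $\rho$ of a given residue. So the collection is spread, by (3). Lemma 6, with reserves $R'_X,R'_Y,R'_C$, completes the rainbow labelling. The classes $W_i$ are unused, and (a) holds.

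For (b), note that $|P_1\cup M_1|=|Q\setminus S|+2\eta n+o(n)$, and that all but $o(n)$ vertices of $Q\setminus S$ have labels in this set. Hence at most $3\eta n$ of its elements lie outside $\varphi(Q)$. The expressions $z$ and $c-z$ have different linear parts. By typicality, at least $p_i|Q|-o(n)$ elements $z\in P_1\cup M_1$ satisfy $c-z\in W_i$. This proves (b), with room to spare.

Finally, (R1) lets us relabel any one leaf, as in Step 3, with a far label of either parity. This gives the last assertion. ∎

## 5. Proof of Theorem 2

Let $T$ have bipartition $(A,B)$, $n$ edges and at least $\delta n$ non-leaves, where $\delta\le1$. Put
$$q=\delta/10,\qquad\beta=10^{-7}\delta.$$

One side, say $B$, contains at least $\delta n/2$ non-leaves. Summing degrees over $B$ gives $n\ge|B|+\delta n/2$. As $|A|+|B|=n+1$, both sides have size at most $(1-\delta/2)n+1$. Thus, when applying Proposition 7 to a subforest of $T$ with $\varepsilon\le q$, we may request three classes of density $q$ in each of $X$ and $Y$.

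Let $J$ be the set of vertices adjacent to a leaf.

### 5.1. The case $|J|\ge3\beta n$

At most $2\sqrt n$ vertices have degree greater than $\sqrt n$. After swapping the sides if necessary, choose a set $Q\subseteq J\cap A$ of $m=\lceil\beta n\rceil$ vertices of degree at most $\sqrt n$. Delete one leaf at each vertex of $Q$ to obtain $F$.

Apply Proposition 7 with $\varepsilon=q^3\beta^2/1000$. Request classes $W,W'\subseteq Y$ of density $q$ and $D\subseteq C$ of density $m/n-\varepsilon$. Let $C^*\supseteq D$ be the set of the $m$ unused colours. It suffices to find a bijection $c:Q\to C^*$ for which the leaf labels $c(v)-\varphi(v)$ are distinct elements of $W\cup W'$.

For $m-\lceil\varepsilon n\rceil$ vertices $v\in Q$, take the system with slots $z$ in $D$ and $z-\varphi(v)$ in $W$. These are gadgets by (a), and they are spread because $\varphi$ is injective on $Q$. Lemma 6 defines $c$ on all but at most $2\varepsilon n$ vertices.

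We extend $c$ one vertex at a time, using three new labels from $W'$ at each step. At most $6\varepsilon n$ elements of $W'$ are ever used.

We need a standard mixing estimate. Let $f=1_{W'}-q$. Expanding the product and using typicality gives
$$\mathbb E\, f(x-y)f(x-y')f(x'-y)f(x'-y')=o(1).$$
Two applications of Cauchy–Schwarz then give, uniformly for $I,I'\subseteq\mathbb Z_n$,
$$|\{(x,y)\in I\times I':x-y\in W'\}|=q|I||I'|+o(n^2).\tag{4}$$

Let $v_0\in Q$ and $c_0\in C^*$ be unassigned. Among the assigned vertices, put
$$Q_1=\{v:c(v)-\varphi(v_0)\in W'\},\qquad Q_2=\{v:c_0-\varphi(v)\in W'\}.$$
By (a) and typicality, $|Q_1|\ge q(m-\varepsilon n)-2\varepsilon n-o(n)\ge qm/2$. By (b), $|Q_2|\ge qm-3\varepsilon n\ge qm/2$. Hence, by (4), at least $q^3m^2/4-o(n^2)$ pairs $(v_1,v_2)\in Q_1\times Q_2$ have all three of
$$c(v_1)-\varphi(v_0),\qquad c(v_2)-\varphi(v_1),\qquad c_0-\varphi(v_2)$$
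in $W'$.

Since $c$ and $\varphi|_Q$ are injective, at most $18\varepsilon n^2$ of these pairs give an already used label. At most $4n$ have $v_1=v_2$ or give two equal labels. As $q^3m^2/4\ge250\varepsilon n^2$, some pair remains.

Simultaneously assign $c(v_1)$ to $v_0$, $c(v_2)$ to $v_1$, and $c_0$ to $v_2$. This enlarges the assignment by one vertex. Repeating the step completes the labelling.

### 5.2. The case $|J|<3\beta n$

Put $k=205$. In the tree formed by the non-leaves of $T$, every leaf belongs to $J$, so at most $|J|$ vertices have degree at least three. Remove these vertices and $J$. What remains is a union of at most $6\beta n$ paths, all of whose vertices have degree two in $T$. We can therefore find at least
$$\frac{(\delta-6\beta)n}{k+1}-6\beta n\ge7\beta n$$
vertex-disjoint paths with $k$ edges, all of whose vertices have degree two in $T$.

Set
$$\gamma=\gcd(2,n),\qquad \sigma=\frac{(\beta/2)^{2k}}{24k^3},\qquad\varepsilon=\frac\sigma5,$$
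$$h=\lfloor\beta n\rfloor,\qquad s=\lfloor\sigma n\rfloor,\qquad r=\frac{(k-1)s}{\gamma}\le h.$$
Choose $3\gamma h$ of the paths as *switch paths* and $s$ others as *cover paths*. Delete their interior vertices to obtain a forest $F$ with $n-k(3\gamma h+s)$ edges.

Apply Proposition 7 with $Q=\emptyset$. Request classes $X_1,X_2,X_3\subseteq X$ and $Y_1,Y_2,Y_3\subseteq Y$ of density $q$, and colour classes $D,E,E',C_3$ with
$$p(D)=\frac{3\gamma h(k-1)}n,\quad p(E)=\frac{\gamma(h+r)}n+\varepsilon,\quad p(E')=\frac{2\gamma h}n+\varepsilon,\quad p(C_3)=\varepsilon.$$
These four densities and $e(F)/n$ sum to $1-s/n+3\varepsilon\le1-\varepsilon$, as required. By (a), the ends of all deleted paths have far labels.

Every leaf of $T$ is a leaf of $F$. So, if $n$ is even, we may also require
$$\sum_{v:\ \deg_T(v)\text{ odd}}\varphi(v)\equiv\sum_{c\in\mathbb Z_n}c\pmod2.\tag{5}$$

**Step 1: choose template colours.** Take $\gamma$ disjoint templates with parameters $h,r$, indexed by $\tau\in\{0,\dots,\gamma-1\}$. Identify their left vertices with the switch paths.

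For each right vertex $y$ of template $\tau$, we choose $a_y\in\mathbb Z_n$ and give $y$ the colour $2a_y+\tau$. These colours are to be distinct, lying in $E$ for flexible vertices and in $E'$ for fixed vertices.

A *combination* consists of a left vertex and a nonzero formal sum $\sum\lambda_ya_y$ over its neighbours, with integer coefficients $|\lambda_y|\le2$. There are $O(n)$ combinations. We require that
$$\text{every combination is far, and each residue is the value of }O(\sqrt n)\text{ combinations.}\tag{6}$$

Choose the $a_y$ one at a time. Each choice determines $O(1)$ new combinations. Forbid these from taking a value that is not far or has already been taken at least $\sqrt n$ times. This excludes $O(\sqrt n)$ choices.

If $y$ is flexible, typicality gives $\gamma(h+r)+\varepsilon n+o(n)$ choices with $2a_y+\tau\in E$. At most $\gamma(h+r)$ of them repeat a colour, since different templates use different parities. So a valid choice exists. The same argument works for fixed vertices, and (6) follows.

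**Step 2: prepare the switch paths.** Let $v_0\dots v_k$ be a switch path in template $\tau$. Write the colours of its template neighbours as $2a_1+\tau,\dots,2a_m+\tau$, where $1\le m\le100$. Put
$$w_i=v_{2i+3}\quad(0\le i\le m),\qquad u_i=v_{2i+2}\quad(1\le i\le m).$$
Note that $2m+3\le k-2$.

Take variables $z,z_1,\dots,z_m$. For $1\le j\le m$, define *state $j$* of the path by
$$\begin{aligned}
\varphi_j(v_2)&=z,\\
\varphi_j(w_i)&=\tau-z+(a_1+\dots+a_i)+2a_j\mathbf 1_{i<j},\\
\varphi_j(u_i)&=z_i-\varphi_j(w_{i-1})+a_i\mathbf 1_{i=j}.
\end{aligned}$$
Label every other interior vertex, including $v_1$ and $v_{k-1}$, by its own new variable, the same in all states.

The edge $v_2w_0$ has colour $2a_j+\tau$. The edges $w_{i-1}u_i$ and $u_iw_i$ have colours $z_i$ and $z_i+a_i$, in that order if $i\ne j$ and in the opposite order if $i=j$. The label of $w_m$ does not depend on $j$. Thus **state $j$ uses the colour $2a_j+\tau$ and a set of $k-1$ colours that does not depend on $j$.**

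Form a system with these $k-1$ common colours as slots in $D$. Add a slot in $X_1$ or $Y_1$, as appropriate, for each formally distinct expression labelling an interior vertex in some state. Here we regard the $a_i$ as indeterminates. Different vertices never have the same expression. In particular, in a label of $w_i$, exactly $a_1,\dots,a_i$ among the $a$'s have odd coefficients.

Proportional linear parts occur only within the following groups:

* the labels of $v_2,w_0,\dots,w_m$;
* the different labels of a single $u_i$;
* the colours $z_i$ and $z_i+a_i$;
* the label of $v_1$ and the colour of $v_0v_1$;
* the label of $v_{k-1}$ and the colour of $v_{k-1}v_k$.

Two slots with equal linear parts differ by a combination or, up to sign, by the label of an end of the path. So the system is a gadget. Each offset is a combination, $\tau$ plus a combination, or an end label up to sign. By (6), only $O(\rho\sqrt n)=o(n)$ of these gadgets have an offset within distance $\rho$ of a given residue. Hence they are spread.

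In total there are $p(D)n$ colour slots and at most $6h\cdot100k\le qn$ label slots. Lemma 6, with reserves $X_3,Y_3,C_3$, places all the gadgets disjointly. We choose their states at the end.

**Step 3: assign the leftover colours.** Let $L$ be the set of colours that are not used by $F$, not used by gadget slots, and not template colours. Then
$$|L|=k(3\gamma h+s)-3\gamma h(k-1)-\gamma(3h+r)=s.$$
Assign these colours bijectively to the cover paths, writing $c_P$ for the colour assigned to $P$.

Suppose for the rest of this step that $n$ is even, and work mod $2$. For a deleted path $P$, let $b_P$ be the sum of its end labels. The colours in any labelling of $P$ sum to $b_P$.

Let $\Sigma$ be the sum of the colours of $F$. The left side of (5) is
$$\sum_{v\in V(F)}\deg_T(v)\varphi(v)\equiv\Sigma+\sum_{P\text{ switch}}b_P+\sum_{P\text{ cover}}b_P.$$
The common colours of a switch path $P$ in template $\tau$ sum to $b_P+\tau$. Exactly $3h+r$ template colours are odd. So the right side of (5) is
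$$\Sigma+\sum_{P\text{ switch}}b_P+3h+(3h+r)+\sum_{P\text{ cover}}c_P.$$
Since $r=102s$ is even, it follows that $b_P+c_P$ is odd for an even number of cover paths.

Set $o_P=101$ for half of those paths, $o_P=103$ for the other half, and $o_P=102$ for all other cover paths. Then
$$o_P\equiv b_P+c_P\pmod 2,\qquad\sum_Po_P=\sum_P(k-1-o_P)=r,\tag{7}$$
where the two sums are taken in the integers.

**Step 4: label the cover paths.** We treat the cover paths $P=v_0\dots v_k$ in turn. The edge $v_2v_3$ will have colour $c_P$, and all other edges will have flexible template colours.

If $n$ is even, prescribe exactly $o_P$ of those other edges to be odd and the rest even. By (7), this determines parities $e_i\in\{0,1\}$ for the interior labels that are consistent with both end labels. If $n$ is odd, put $e_i=0$.

Label $v_i$ by $2z_i+e_i$ for $1\le i\le k-1$, $i\ne3$, and label $v_3$ by $c_P-2z_2-e_2$. Form the system requiring these labels to lie in $X_2$ or $Y_2$, as appropriate, and the $k-1$ colours other than $c_P$ to lie in $E$.

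Equal linear parts occur only for the label of $v_1$ and the first colour, and for the label of $v_{k-1}$ and the last colour. The differences are end labels, so the system is separated. It has complexity at most $2k$, and its product of densities is at least $(\beta/2)^{2k}$.

The set $L$ and the elements used by earlier cover paths number at most
$$3ks\le\frac{(\beta/2)^{2k}n}{8k^2}.$$
Lemma 5 gives a placement avoiding them. Its colour slots take values in $E\setminus L$, which is exactly the set of flexible template colours.

**Step 5: choose the states.** The cover paths have now used all of $L$ and exactly $r$ flexible colours from each template. For even $n$ this is (7), and for odd $n$ it is the definition of $r$.

Each template has a perfect matching between its switch paths and its remaining colours. Put every switch path into the state corresponding to its matched colour. Every colour is now used exactly once, and the labels are distinct on each side of $T$. This proves Theorem 2, and with it Theorem 1. ∎
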